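\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\Pp}{\mathrm{P}}
\newcommand{\Ee}{\mathrm{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dF}{\mathrm{dFWER}}

\title{A sequential rejection principle for directional error control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sequential rejection principle of Goeman and Solari bounds the probability
of rejecting a true null hypothesis. It gives no protection against reporting
the wrong sign for a rejected two-sided hypothesis. We strengthen its conclusion
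to cover both kinds of error for Bonferroni-based procedures with jointly normal
or $t$ statistics, whatever their correlation matrix. The general result applies
to every monotone critical value function. It uses a safeguard on the transfer
of significance levels, which leaves several standard procedures unchanged, and
it loses an explicit factor, smaller than $1.0001$ for normal statistics at
$\alpha=0.05$. For Holm's procedure and the fixed sequence procedure nothing is
lost: without any modification, they control the directional familywise error at
level $\alpha$, for every $\alpha$, every number of hypotheses and every
correlation matrix. For Holm's procedure this settles, in the normal model, the
question of dependence left open by Shaffer (1980). A counterexample shows that
the two conditions of the original principle do not by themselves give
directional control, even for normal statistics.
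\end{abstract}

\section{Introduction}

Many multiple testing procedures pass the significance level of a rejected
hypothesis on to the hypotheses that remain. Examples are the procedure of Holm
(1979), the fixed sequence and fallback procedures [Wiens and Dmitrienko (2005)]
and the graphical procedures of Bretz et al.\ (2009) and Burman, Sonesson and
Guilbaud (2009). Goeman and Solari (2010) explained the validity of all of these
by one theorem, the sequential rejection principle. When the tests are
two-sided, however, a rejection is almost always reported together with a sign.
A wrong sign is an error of type III, and the principle does not count it.

This paper extends the principle to the \emph{directional familywise error}, the
probability of at least one error of type I or type III. The obstacle is that a
correctly signed rejection releases its level, although the same hypothesis
could have produced a wrong sign. There is then no fixed ``critical case'' to
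which the analysis can be reduced. We replace it by a random one, in which
exactly those false hypotheses are rejected whose estimates have the correct
sign. For normal statistics this yields a general directional principle
(Theorem~\ref{principle}). A finer argument shows that Holm's procedure controls
the directional familywise error at exactly its nominal level under arbitrary
correlation (Theorem~\ref{holm}).

Earlier results of this kind rest on independence or on special dependence
structures. Shaffer (1980) proved directional control for Holm's procedure with
independent statistics, under conditions on the marginal distributions, and gave
a counterexample with Cauchy statistics. Finner (1999) extended her theorem to a
large class of closed testing procedures and to conditionally independent
$t$ statistics; see also Westfall, Bretz and Tobias (2013). Without
distributional assumptions, little more is possible than applying Holm's
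procedure to twice as many one-sided hypotheses [Bauer et al.\ (1986)]. Guo and
Romano (2015) treated block dependence and positive dependence using modified
procedures, and remarked that the approach of Goeman and Solari does not apply
to directional errors. For the fixed sequence procedure, Grandhi, Guo and Romano
(2016) proved control under independence, for two jointly normal statistics, and
under further positive dependence and likelihood ratio conditions. To our
knowledge, neither procedure was previously known to be valid for an arbitrary
normal correlation matrix.

Two ingredients of our proofs are borrowed. Heller and Solari (2024) obtained
directional control for independent statistics by conditioning on the observed
signs, building on the conditional $p$-values of Zhao, Small and Su (2019) and
Ellis, Pecanka and Goeman (2020). Our random critical case is their set of
correct signs. Under dependence we cannot condition on all signs at once, and we
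condition instead on a line, as Fithian and Lei (2022) did for the false
discovery rate. What is new is the way in which the level is shared between
lines of different directions.

Section~\ref{sec:principle} states and proves the general principle.
Section~\ref{sec:bonf} applies it to well-known procedures, and
Section~\ref{sec:holm} gives the exact result for Holm's procedure. The
counterexamples and the proof of a tail inequality are in the appendices.

\section{Sequential rejection with directional claims}\label{sec:principle}

We observe $X\sim N_m(\theta,\sigma^2\Sigma)$, where $\Sigma=(\rho_{il})$ is an
arbitrary, possibly singular, correlation matrix. Either $\sigma$ is known, in
which case we put $S=\sigma$ and $\nu=\infty$, or we also observe $S$,
independent of $X$, with $\nu S^2/\sigma^2\sim\chi^2_\nu$ and $\nu\geq1$. The
hypothesis $H_i\colon\theta_i=0$ is tested with $T_i=X_i/S$. This covers any
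finite collection of contrasts in a normal linear model. Write
\[
q(c)=\Pp(|t_\nu|\geq c),
\]
where $t_\infty$ is standard normal, and put $q^{-1}(0)=\infty$. We identify
hypotheses with their indices and write $\cF=\{i\colon\theta_i\neq0\}$.
Throughout, $0<\alpha<1$.

A successor function $\cN$ defines a procedure through $\cR_0=\varnothing$ and
$\cR_{k+1}=\cR_k\cup\cN(\cR_k)$, with final rejected set $\cR_\infty$. Each
rejection of $H_i$ comes with the claim that $\theta_i$ has the sign of $X_i$.
The directional familywise error is
\[
\dF=\Pp(\theta_iX_i\leq0\text{ for some }i\in\cR_\infty).
\]
It is at least as large as the ordinary familywise error
$\Pp(\cR_\infty\not\subseteq\cF)$.

\subsection{The principle}

Theorem 1 of Goeman and Solari (2010) states that
$\Pp(\cR_\infty\not\subseteq\cF)\leq\alpha$ if, for all parameter values,
\begin{equation}\label{GS}
\cN(\cR)\subseteq\cN(\cS)\cup\cS\quad\text{whenever }\cR\subseteq\cS,
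\qquad\text{and}\qquad
\Pp\bigl(\cN(\cF)\subseteq\cF\bigr)\geq1-\alpha .
\end{equation}
A Bonferroni-based procedure is specified by levels $\alpha_i(\cR)\geq0$,
$i\notin\cR$, with critical values $c_i(\cR)=q^{-1}(\alpha_i(\cR))$. Its
\emph{ordinary} successor function is
$\{i\notin\cR\colon|T_i|\geq c_i(\cR)\}$. The two conditions in (\ref{GS}) then
follow from
\begin{align}
\alpha_i(\cR)&\leq\alpha_i(\cS)
 &&\text{for all }\cR\subseteq\cS\text{ and }i\notin\cS,\label{mono}\\
\sum_{i\notin\cR}\alpha_i(\cR)&\leq\alpha
 &&\text{for all }\cR.\label{bonf}
\end{align}

Let $r_{il}$ be known constants with $|\rho_{il}|\leq r_{il}\leq1$. If nothing
is known about $\Sigma$, take $r_{il}=1$. The \emph{guarded} successor function
is
\begin{equation}\label{guard}
\begin{split}
\cN(\cR)=\bigl\{i\notin\cR\colon{}&\text{for some }\cD\subseteq\cR
 \text{ with }\alpha_i(\cD)>0,\\
&|T_i|\geq c_i(\cD)\text{ and }|T_l|\geq r_{il}c_i(\cD)
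 \text{ for all }l\in\cD\bigr\}.
\end{split}
\end{equation}
In words, $H_i$ may use the level released by earlier rejections provided that
these were strong enough, relative to the critical value now being applied. We
show in Section~\ref{sec:bonf} that this is often automatic.

\begin{theorem}[Directional sequential rejection principle]\label{principle}
Suppose that (\ref{mono}) and (\ref{bonf}) hold. For all $\theta$, $\sigma$ and
$\Sigma$, the procedure based on (\ref{guard}) satisfies
\[
\dF\leq\frac{\alpha}{1-\delta},\qquad\delta=q\bigl(2q^{-1}(\alpha)\bigr).
\]
If each function $\alpha_i(\cdot)$ takes at most one nonzero value, then
$\dF\leq\alpha$.
\end{theorem}

For $\nu=\infty$ and $\alpha=0.05$ we have $\delta<10^{-4}$, and the bound is
below $0.050005$. Since $\delta$ increases with $\alpha$, running the procedure
at level $\alpha(1-\delta)$ always gives $\dF\leq\alpha$.

The idea of the proof is as follows. Let $\cC$ be the set of false hypotheses
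whose estimates have the correct sign. By (\ref{bonf}), the levels
$\alpha_i(\cC)$ add up to at most $\alpha$ at every point of the sample space,
so it suffices to bound the probability that $H_i$ causes a first error by its
expected level. Take a point at which this happens, and move along the
regression line of $X$ on $X_i$. The guard ensures that the earlier rejections
keep their signs over a long stretch of this line. On that stretch $H_i$
collects enough level to pay for its errors on the whole line.

\subsection{Sharing the level along lines}\label{sec:lines}

In all proofs we take $\sigma=1$ and, after changing the signs of some
coordinates, $\theta_i\geq0$ for all $i$. Then
$\cC=\{l\in\cF\colon X_l>0\}$. Let $(Y_j)_{j\in J}$ be the list consisting of
$-X_i$ for every $i$ and of $X_i$ for every $i\notin\cF$, and let $i(j)$ be the
hypothesis to which $Y_j$ belongs. A rejection of $H_i$ is an error precisely
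when $Y_j>0$ for some $j$ with $i(j)=i$. Each $Y_j$ has variance 1 and mean
$\mu_j\leq0$. Each $i\notin\cC$ has at most one positive $Y_j$, and each
$i\in\cC$ has none.

Fix $j$ and let $v=\operatorname{Cov}(X,Y_j)$. The residual $B=X-Y_jv$ is
independent of $(Y_j,S)$. If $\nu<\infty$, put $Q^2=Y_j^2+\nu S^2$ and
$S(u)=\{(Q^2-u^2)/\nu\}^{1/2}$. If $\nu=\infty$, put $Q=\infty$ and $S(u)=1$.
For fixed $B$ and $Q$, we call the set of data points
\[
z(u)=\bigl(B+uv,\,S(u)\bigr),\qquad0<u<Q,
\]
a \emph{$j$-line}. The $j$-lines partition $\{Y_j>0\}$. On a $j$-line we have
$Y_j=u$, the function $S(u)$ is nonincreasing, and each $X_l$ and each $Y_k$ is
affine in $u$, with slope equal to its correlation with $Y_j$.

Let $U$ have the conditional distribution of $Y_j$ given $B$, $Q$ and $Y_j>0$,
and let $G(u)=\Pp(U>u)$. The function $G$ is continuous, with $G(0)=1$ and
$G(u)=0$ for $u\geq Q$. The following inequality is proved in
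Appendix~\ref{app:tail}.

\begin{lemma}\label{tail}
Let $a,h,c\geq0$. If $h\geq cS(u)$ for some $u\in[0,Q)$ with $u\leq a+h$, then
\[
G(a+h)\leq q(c)\,G(a).
\]
\end{lemma}

The next lemma takes over the role of the single-step condition.

\begin{lemma}\label{share}
For $j\in J$, let $E_j\subseteq\{Y_j>0\}$ be an event, and let $g_j\geq0$ be a
function of the data that vanishes when $Y_j\leq0$. Suppose that, for some
$\gamma>0$, on every $j$-line
\begin{equation}\label{line}
\gamma\,\Pp\bigl(z(U)\in E_j\bigr)\leq\Ee\,g_j\bigl(z(U)\bigr).
\end{equation}
Then $\gamma\,\Pp(\bigcup_jE_j)\leq\Ee\sum_jg_j$.
\end{lemma}

\begin{proof}
Multiply (\ref{line}) by $\Pp(Y_j>0\mid B,Q)$ and take expectations to obtain
$\gamma\Pp(E_j)\leq\Ee g_j$. Then sum over $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{principle}]
For $j\in J$ and $i=i(j)$, let $E_j$ be the event that, for some
$\cD\subseteq\cC\setminus\{i\}$ with $\alpha_i(\cD)>0$,
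\begin{equation}\label{Ej}
Y_j\geq c_i(\cD)S\qquad\text{and}\qquad
X_l\geq r_{il}c_i(\cD)S\quad\text{for all }l\in\cD.
\end{equation}
At the first step at which the procedure makes an error, all earlier rejections
belong to $\cC$. Hence $\dF\leq\Pp(\bigcup_jE_j)$. Define
$g_j=\alpha_{i(j)}(\cC)$ if $Y_j>0$, and $g_j=0$ otherwise. Then
\begin{equation}\label{sum}
\sum_jg_j\leq\sum_{i\notin\cC}\alpha_i(\cC)\leq\alpha .
\end{equation}

Fix a $j$-line and let $A=\{u\colon z(u)\in E_j\}$, which we may assume to be
nonempty. Take $s\in A$ and a corresponding set $\cD$. Put $c=c_i(\cD)$ and
$h=cS(s)$, so that $h\leq s$. For $l\in\cD$, the coordinate $X_l$ is positive at
$s$, is at least $|\rho_{il}|h$ there, and has slope $\pm\rho_{il}$. It is
therefore positive whenever $|u-s|<h$. For such $u$ we have $\cD\subseteq\cC$,
and (\ref{mono}) gives
\begin{equation}\label{window}
g_j\bigl(z(u)\bigr)\geq q(c)\qquad\text{if }|u-s|<h.
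\end{equation}
By (\ref{bonf}), $c\geq q^{-1}(\alpha)$. Lemma~\ref{tail} gives
$G(s+h)\leq q(2c)G(s-h)\leq\delta G(s-h)$ and $G(s)\leq q(c)G(s-h)$.
Consequently,
\[
\Ee\,g_j\bigl(z(U)\bigr)\geq q(c)\{G(s-h)-G(s+h)\}\geq(1-\delta)G(s).
\]
Letting $s$ tend to $\inf A$ proves (\ref{line}) with $\gamma=1-\delta$. The
first assertion now follows from Lemma~\ref{share} and (\ref{sum}).

For the second assertion, suppose first that $\nu=\infty$. Then $h=c$ is the
same for all $s\in A$. By (\ref{window}), $g_j\geq q(c)$ on the union of the
intervals $(s-c,s+c)$, $s\in A$. Each connected component of this union has the
form $(a-c,b+c)$ with $c\leq a\leq b\leq\infty$, and meets $A$ only within
$[a,b]$. By Lemma~\ref{tail}, it contributes at least
\[
q(c)\{G(a-c)-G(b+c)\}\geq G(a)-G(b)
\]
to $\Ee\,g_j(z(U))$. Summing over the components gives (\ref{line}) with
$\gamma=1$. We have shown, without using (\ref{bonf}), that
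\[
\dF\leq\Ee\sum_{i\notin\cC}q_\infty\bigl(c_i(\cC)\bigr),
\]
where $q_\infty$ is the function $q$ for $\nu=\infty$. If $\nu<\infty$, apply
this inequality conditionally on $S$, with critical values $c_i(\cdot)S$. Since
$\cC$ is independent of $S$ and $\Ee\,q_\infty(cS)=q(c)$, we obtain in both
cases $\dF\leq\Ee\sum_{i\notin\cC}\alpha_i(\cC)\leq\alpha$.
\end{proof}

\section{Bonferroni-based methods}\label{sec:bonf}

A condition on the critical values alone ensures that the guard changes nothing.

\begin{corollary}\label{clear}
Assume (\ref{mono}) and (\ref{bonf}). Suppose that, whenever $i\notin\cR$ and
$\alpha_i(\cR)>0$, there is a set $\cD\subseteq\cR$ with
$\alpha_i(\cD)=\alpha_i(\cR)$ and
\begin{equation}\label{clearance}
r_{il}\,c_i(\cR)\leq c_l(\cR\setminus\{l\})\qquad\text{for all }l\in\cD.
\end{equation}
Then the ordinary and guarded procedures coincide, so that
Theorem~\ref{principle} holds for the ordinary procedure.
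\end{corollary}

\begin{proof}
Suppose that both procedures have reached the set $\cR$. By (\ref{mono}), every
guarded rejection is an ordinary rejection, and every $l\in\cR$ satisfies
$|T_l|\geq c_l(\cR\setminus\{l\})$. By (\ref{clearance}), every ordinary
rejection at the next step is then also a guarded rejection. The result follows
by induction.
\end{proof}

The fixed sequence procedure has $\alpha_i(\cR)=\alpha$ if
$\{1,\ldots,i-1\}\subseteq\cR$, and $\alpha_i(\cR)=0$ otherwise. Condition
(\ref{clearance}) holds with $r_{il}=1$, and there is only one nonzero level.
Hence $\dF\leq\alpha$ for every $m$ and every $\Sigma$. In contrast, with
arbitrary joint distributions the $i$th hypothesis must be tested at level
$\alpha/2^{i-1}$, in the sense that these levels are valid and none of them can
be raised [Grandhi, Guo and Romano (2016)].

The fallback procedure with weights $w_i\geq0$, $\sum_iw_i=1$, has
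$\alpha_i(\cR)=\alpha(w_k+\cdots+w_i)$, where $k\leq i$ is the smallest index
for which $\cD=\{k,\ldots,i-1\}\subseteq\cR$. For $l\in\cD$ we have
\[
\alpha_l(\cR\setminus\{l\})=\alpha(w_k+\cdots+w_l)\leq\alpha_i(\cR),
\]
so (\ref{clearance}) again holds with $r_{il}=1$. The unmodified fallback
procedure therefore has $\dF\leq\alpha/(1-\delta)$ for all weights and every
$\Sigma$.

Finally, consider any graphical, gatekeeping or tree-based procedure that
satisfies (\ref{mono}) and (\ref{bonf}), and whose nonzero levels are at least
$\alpha/K$. Condition (\ref{clearance}) holds with $\cD=\cR$ as soon as
\[
\max_{i\neq l}|\rho_{il}|\leq q^{-1}(\alpha)/q^{-1}(\alpha/K).
\]
For $\nu=\infty$, $\alpha=0.05$ and $K=10$, this allows all correlations between
$-0.69$ and $0.69$. Outside this range the guarded procedure remains available.

\section{Holm's procedure}\label{sec:holm}

Holm's procedure has $\alpha_i(\cR)=\alpha/(m-|\cR|)$. It satisfies
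(\ref{clearance}) with $r_{il}=1$, so its directional familywise error is at
most $\alpha/(1-\delta)$. The factor can be removed.

\begin{theorem}\label{holm}
For every $m$, $\alpha\in(0,1)$, $\nu\in[1,\infty]$, $\theta$, $\sigma$ and
$\Sigma$, Holm's procedure applied to the two-sided $p$-values $q(|T_i|)$
satisfies $\dF\leq\alpha$.
\end{theorem}

The bound is approached when $\theta_1=0$ and all other means tend to infinity,
so it is sharp for every $m$ and $\Sigma$.

The loss in Theorem~\ref{principle} arises far out on a line, where an earlier
rejection may change sign and reclaim its level. We now let the largest error
keep that level. Another line may then be deprived of its share at some points.
We show that it recovers enough on the stretch that follows the last such point.

\begin{proof}[Proof of Theorem~\ref{holm}]
Write $c_n=q^{-1}(\alpha/n)$ for $n\geq1$. The indicator of an error is locally
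constant outside the null set on which $|X_i|=c_nS$ for some $i$ and $n\leq m$.
Hence $\dF$ is continuous in $\Sigma$, and we may assume that $\Sigma$ is
nonsingular.

\emph{Step 1: the error events.} Put $M=\max_jY_j$ and
$\cL=\{l\colon X_l>M\}$, and note that $\cL\subseteq\cF$. Define
\[
E_j=\bigl\{Y_j=M>0,\quad M\geq c_{m-|\cL|}S,\quad
X_l\geq c_2S\text{ for all }l\in\cL\bigr\}.
\]
Almost surely the $|X_l|$ are distinct. If an error is made, then $M>0$, and the
hypothesis $i(j)$ with $Y_j=M$ is rejected, because Holm's procedure rejects in
decreasing order of $|X_l|$. The hypotheses that precede it in this order are
exactly those in $\cL$. Its critical value is thus $c_{m-|\cL|}$, and each
member of $\cL$ has passed a critical value of at least $c_2$. Hence
$\dF\leq\Pp(\bigcup_jE_j)$.

Every $j$-line that meets $E_j$ has a \emph{first point} in $E_j$. To see this,
let $s$ be the infimum of the $u$ with $z(u)\in E_j$. These $u$ satisfy
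$u\geq c_1S(u)$, so $s>0$. Each $X_l-u$ is continuous and nonincreasing along
the line, so $\{l\colon X_l>u\}$ is constant on some interval $[s,s+\eta)$. The
weak inequalities that define $E_j$ therefore pass to the limit $s$. Write
$\cL^j$ for the value of $\cL$ at the first point. It depends only on the line,
and $i(j)\notin\cL^j$.

\emph{Step 2: the shares.} At each data point define a set $I\subseteq J$ as
follows. Start with $\{k\colon Y_k>0\}$. If the point lies in some $E_j$ and $j$
is the only index with $Y_j=M$, \emph{remove} every $k$ with $i(k)\in\cL^j$,
where $\cL^j$ refers to the $j$-line through the point. Put $g_k=\alpha/|I|$ for
$k\in I$, and $g_k=0$ otherwise. Then $\sum_kg_k\leq\alpha$, and at every point
\begin{equation}\label{count}
|I|\leq m-|\cC|.
\end{equation}
By Lemma~\ref{share}, it remains to prove (\ref{line}) with $\gamma=1$.

Fix a $k$-line that meets $E_k$, and let $z(s)$ be its first point. Put
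$n=m-|\cL^k|$, $e=\Pp(z(U)\in E_k)$ and $\bar g=\Ee\,g_k(z(U))$. We must show
that $\bar g\geq e$. Since $s\geq c_nS(s)$, Lemma~\ref{tail} gives
\begin{equation}\label{eG}
e\leq G(s)\leq\alpha/n .
\end{equation}

\emph{Step 3: lines on which $k$ is not removed at any $u<s$.} For $0<u<s$ and
$l\in\cL^k$, we have $X_l>s-(s-u)>0$ at $z(u)$. By (\ref{count}),
$g_k\geq\alpha/n$ there. For $u>s$, the index $k$ is the only maximizer, since
all other $Y_j$ have slope less than 1. If, in addition, $z(u)\in E_k$, then $I$
contains $k$ and no index belonging to a member of $\cL^k$, so again
$g_k\geq\alpha/n$. Using (\ref{eG}), we find
\[
\bar g\geq G(s)\{1-G(s)+e\}=e+\{1-G(s)\}\{G(s)-e\}\geq e .
\]

\emph{Step 4: a removal occurs far from $s$.} Suppose now that $k$ is removed at
$z(u)$ for some $u\in(0,s)$. Thus $z(u)\in E_j$ for some $j$, and
$l=i(k)\in\cL^j$. In particular, $l\neq i(j)$ and $Y_k=-X_l$. Let $M'$, $S'$ and
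$\cL'$ be the values of $M$, $S$ and $\cL$ at $z(u)$. Let
$\rho\in(-1,1)$ be the correlation of $Y_j$ and $Y_k$.

Follow the $j$-line through $z(u)$ back to its first point, at which $Y_j$ has
some value $s_j\in(0,M']$. At that point $S\geq S'$ and
$X_l=-u+\rho(M'-s_j)$. Since $l\in\cL^j$, the definition of $E_j$ gives
$-u+\rho(M'-s_j)\geq c_2S'$. It follows that
\begin{equation}\label{one}
\rho>0\qquad\text{and}\qquad u\leq\rho M'-c_2S'.
\end{equation}
Next, follow the $k$-line forward to $z(s)$. There $Y_k$ is maximal, so
$M'+\rho(s-u)\leq s$. Together with (\ref{one}), this yields
\[
(1-\rho)(s-u)\geq M'-u\geq(1-\rho)M'+c_2S',
\]
and hence
\begin{equation}\label{gap}
s\geq u+M'+c_2S'.
\end{equation}

\emph{Step 5: recovering the share.} Put $n'=m-|\cL'|$ and $\lambda=\alpha/n'$.
Neither $i(j)$ nor $l$ belongs to $\cL'$, so $n'\geq2$ and $\lambda\leq1/2$.
Since $z(u)\in E_j$, we have $M'\geq c_{n'}S'$. Lemma~\ref{tail}, applied twice
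on the $k$-line, and (\ref{gap}) give
\begin{equation}\label{two}
G(u+M')\leq\lambda G(u),\qquad
G(s)\leq\frac{\alpha}{2}\,G(u+M')\leq\frac{\lambda}{2}\,G(u).
\end{equation}
The coordinates in $\cL'$ exceed $M'$ at $z(u)$, so they stay positive on the
stretch $(u,u+M')$ of the $k$-line. By (\ref{count}), $|I|\leq n'$ on this
stretch, which is contained in $(0,s)$.

Let $a$ be the supremum of the points of $(0,s)$ at which $k$ is removed. Then
$g_k\geq\lambda$ on the possibly empty interval $(a,u+M')$. By (\ref{two}),
\begin{align*}
\bar g&\geq\lambda\{G(a)-G(u+M')\}\\
&\geq\lambda(1-\lambda)G(u)-\lambda\{G(u)-G(a)\}\\
&\geq G(s)-\{G(u)-G(a)\}.
\end{align*}
This holds for every removal point $u\in(0,s)$. Letting $u$ tend to $a$ through
such points gives $\bar g\geq G(s)\geq e$, which completes the proof.
\end{proof}

The theorem carries over to asymptotically normal statistics, such as
standardized estimates for several endpoints with separately estimated
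variances.

\begin{corollary}
Suppose that $T^{(N)}-\theta^{(N)}$ converges in distribution to $N_m(0,\Sigma)$
as $N\to\infty$, where $\Sigma$ is a correlation matrix and $\theta^{(N)}$ is
any sequence of vectors. Apply Holm's procedure with normal critical values to
$T^{(N)}$, and judge its claims against the signs of $\theta^{(N)}$. Then
$\limsup_N\dF\leq\alpha$.
\end{corollary}

\begin{proof}
After passing to a subsequence and changing signs, we may assume that
$\theta^{(N)}_i\geq0$ and $\theta^{(N)}\to\theta\in[0,\infty]^m$. Counting every
rejection of an $H_i$ with $\theta_i=0$ as an error can only enlarge the error
event for large $N$. The boundary of the resulting set in $[-\infty,\infty]^m$
is contained in the union of the sets $\{|x_i|=c_n\}$, which is null for the
limit law. The probabilities therefore converge to the directional familywise
error under $N_m(\theta,\Sigma)$. For the same reason, this value is a limit of
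values for finite mean vectors, and Theorem~\ref{holm} applies.
\end{proof}

\section{Discussion}

In the normal model, the signs that accompany the rejections of Holm's procedure
or of the fixed sequence procedure can be reported without further adjustment
and without any knowledge of the correlations. Every other monotone
Bonferroni-based procedure acquires the same property after the safeguard
(\ref{guard}) and a reduction of its level by the factor $1-\delta$.

The stronger conclusion is obtained in a narrower setting than that of the
original principle, which makes no distributional assumption and allows any
single-step method. Appendix~\ref{app:counter} shows that some restriction of
each kind is needed: the conditions (\ref{GS}) are not sufficient for jointly
normal statistics, and normal marginal distributions are not sufficient for
Holm's procedure.

One natural statement remains unproved. We do not know whether (\ref{mono}) and
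(\ref{bonf}) alone imply $\dF\leq\alpha$ for the ordinary procedure, so that
both the guard and the factor $1-\delta$ could always be dropped. Our results
also do not cover critical values that exploit logical relationships [Shaffer
(1986)] or the joint distribution of the statistics [Romano and Wolf (2005)].

\appendix

\section{Are the original conditions enough? Two counterexamples}
\label{app:counter}

\begin{proposition}
For every $\alpha\in(0,1)$, there are a correlation matrix with $m=4$ and a
procedure with fixed critical values for $|X_1|,\ldots,|X_4|$ that satisfies
(\ref{GS}) for all $\theta$, but has $\dF>\alpha$ for some $\theta$.
\end{proposition}

\begin{proof}
Let $\sigma=1$ be known, and let $\xi$ and $\eta$ be independent standard normal
variables. For small $\varepsilon>0$, put $\tau=(1+\varepsilon^2)^{1/2}$ and
\[
X=\theta+\bigl((\xi+\varepsilon\eta)/\tau,\ (\xi-\varepsilon\eta)/\tau,\
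\xi,\ \eta\bigr).
\]
Define the events
\[
K'=\{|\xi|+\varepsilon|\eta|<a\},\qquad K=K'\cap\{|\xi|<a-\varepsilon\},
\]
with $a$ chosen so that $\Pp(K)=1-\alpha$. Then $a\to q^{-1}(\alpha)>0$ as
$\varepsilon\to0$. Put $b=\varepsilon^{-1/2}$. Use the critical value $a/\tau$
for $H_1$ and $H_2$, and $b$ for $H_4$. For $H_3$, use $a-\varepsilon$ if $H_4$
has been rejected, and $\infty$ otherwise. Monotonicity is clear.

The region $K'\setminus K$ has area $2\varepsilon$, is contained in
$\{|\eta|<1\}$, and remains in a bounded set as $\varepsilon\to0$. Its
probability is therefore at least a constant multiple of $\varepsilon$, which
exceeds $q(b)$ for small $\varepsilon$. If $\theta_4\neq0$, then
$\cN(\cF)\subseteq\cF$ on $K$. If $\theta_4=0$, then $\cN(\cF)\subseteq\cF$ on
$K'\cap\{|\eta|<b\}$, whose probability is at least
$\Pp(K)+\Pp(K'\setminus K)-q(b)\geq1-\alpha$. Thus (\ref{GS}) holds.

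Now take $\theta=(0,0,0,b+1)$. Outside $K'$, either $H_1$ or $H_2$ is rejected.
On $K'\setminus K$ we have $X_4>b$, so $H_4$ is rejected, and then $H_3$. These
type I errors already have probability $\alpha$. On $K\cap\{\eta<-2b-1\}$ we
have $X_4<-b$, which gives a wrong sign. For small $\varepsilon$, this open set
contains $(\xi,\eta)=(0,-2b-2)$, and so has positive probability.
\end{proof}

The second example, in the spirit of Bauer et al.\ (1986), shows that joint
normality matters in Theorem~\ref{holm}. Let $X_1\sim N(0,1)$ and
$X_2\sim N(\theta_2,1)$, with $\theta_2>0$ so large that
$\Pp(X_2\geq c_2)\geq\alpha$, where $c_n=q^{-1}(\alpha/n)$. Couple the two
variables so that $|X_1|\geq c_1$ implies $X_2\geq c_2$. Holm's procedure then
errs on each of the disjoint events $\{|X_1|\geq c_1\}$ and $\{X_2\leq-c_2\}$,
so that $\dF>\alpha$.

\section{Proof of Lemma~\ref{tail}}\label{app:tail}

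The claim is trivial if $a+h\geq Q$. Otherwise, since $S(\cdot)$ and $q$ are
nonincreasing, it suffices to show that
\begin{equation}\label{tailsharp}
\Pp(U>a+h\mid U>a)\leq q\bigl(h/S(a+h)\bigr).
\end{equation}
Write $\mu=\mu_j\leq0$.

If $\nu=\infty$, the conditional density of $U-a$ given $U>a$ is proportional to
$e^{(\mu-a)y}e^{-y^2/2}$ on $y>0$. Its ratio to the density of $|t_\infty|$ is
nonincreasing, which gives (\ref{tailsharp}).

If $\nu<\infty$, the density of $U$ is proportional to
$e^{\mu u}(Q^2-u^2)^{\nu/2-1}$ on $(0,Q)$. Write $U=Q\cos\varphi$. The density
of $\varphi$ is proportional to $e^{\mu Q\cos\varphi}\sin^{\nu-1}\varphi$ on
$(0,\pi/2)$. Put $\kappa=a/Q\in[0,1)$ and, on $\{U>a\}$, define
$\beta\in(0,\pi/2)$ by
\[
\cot\beta=\frac{\cos\varphi-\kappa}{\sin\varphi},
\qquad\text{so that}\qquad
\sqrt{\nu}\cot\beta=\frac{U-a}{S(U)}.
\]
Then $\varphi=\beta-\arcsin(\kappa\sin\beta)$ is an increasing function of
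$\beta$. The conditional density of $\beta$ is proportional to
\[
\sin^{\nu-1}\beta\cdot e^{\mu Q\cos\varphi}\cdot
\Bigl(\frac{\sin\varphi}{\sin\beta}\Bigr)^{\nu-1}\cdot\frac{d\varphi}{d\beta}.
\]
Each of the last three factors is positive and nondecreasing in $\beta$, because
$\mu\leq0$, $\nu\geq1$ and
\[
\frac{\sin\varphi}{\sin\beta}=(1-2\kappa\cos\varphi+\kappa^2)^{1/2},\qquad
\frac{d\varphi}{d\beta}
=1-\Bigl(\frac{\kappa^2-\kappa^2\sin^2\beta}{1-\kappa^2\sin^2\beta}\Bigr)^{1/2}.
\]
Hence $\beta$ is stochastically at least as large as an angle $\beta_0$ with
density proportional to $\sin^{\nu-1}\beta_0$ on $(0,\pi/2)$. For such an angle,
$\sqrt{\nu}\cot\beta_0$ has the distribution of $|t_\nu|$. Thus, given $U>a$,
the variable $(U-a)/S(U)$ is stochastically at most $|t_\nu|$. As it is
increasing in $U$, (\ref{tailsharp}) follows. \qed

\begin{thebibliography}{99}

\bibitem{Bauer}
\textsc{Bauer, P., Hackl, P., Hommel, G.} and \textsc{Sonnemann, E.} (1986).
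Multiple testing of pairs of one-sided hypotheses.
\textit{Metrika} \textbf{33} 121--127.

\bibitem{Bretz}
\textsc{Bretz, F., Maurer, W., Brannath, W.} and \textsc{Posch, M.} (2009).
A graphical approach to sequentially rejective multiple test procedures.
\textit{Stat. Med.} \textbf{28} 586--604.

\bibitem{Burman}
\textsc{Burman, C.-F., Sonesson, C.} and \textsc{Guilbaud, O.} (2009).
A recycling framework for the construction of Bonferroni-based multiple tests.
\textit{Stat. Med.} \textbf{28} 739--761.

\bibitem{Ellis}
\textsc{Ellis, J. L., Pecanka, J.} and \textsc{Goeman, J. J.} (2020).
Gaining power in multiple testing of interval hypotheses via conditionalization.
\textit{Biostatistics} \textbf{21} e65--e79.

\bibitem{Finner}
\textsc{Finner, H.} (1999).
Stepwise multiple test procedures and control of directional errors.
\textit{Ann. Statist.} \textbf{27} 274--289.

\bibitem{Fithian}
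\textsc{Fithian, W.} and \textsc{Lei, L.} (2022).
Conditional calibration for false discovery rate control under dependence.
\textit{Ann. Statist.} \textbf{50} 3091--3118.

\bibitem{Goeman}
\textsc{Goeman, J. J.} and \textsc{Solari, A.} (2010).
The sequential rejection principle of familywise error control.
\textit{Ann. Statist.} \textbf{38} 3782--3810.

\bibitem{Grandhi}
\textsc{Grandhi, A., Guo, W.} and \textsc{Romano, J. P.} (2016).
Control of directional errors in fixed sequence multiple testing.
arXiv:1602.02345.

\bibitem{Guo}
\textsc{Guo, W.} and \textsc{Romano, J. P.} (2015).
On stepwise control of directional errors under independence and some
dependence. \textit{J. Statist. Plann. Inference} \textbf{163} 21--33.
arXiv:1602.02854.

\bibitem{Heller}
\textsc{Heller, R.} and \textsc{Solari, A.} (2024).
Simultaneous directional inference.
\textit{J. R. Stat. Soc. Ser. B} \textbf{86} 650--670. arXiv:2301.01653.

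\bibitem{Holm}
\textsc{Holm, S.} (1979).
A simple sequentially rejective multiple test procedure.
\textit{Scand. J. Statist.} \textbf{6} 65--70.

\bibitem{Romano}
\textsc{Romano, J. P.} and \textsc{Wolf, M.} (2005).
Exact and approximate stepdown methods for multiple hypothesis testing.
\textit{J. Amer. Statist. Assoc.} \textbf{100} 94--108.

\bibitem{Shaffer80}
\textsc{Shaffer, J. P.} (1980).
Control of directional errors with stagewise multiple test procedures.
\textit{Ann. Statist.} \textbf{8} 1342--1347.

\bibitem{Shaffer86}
\textsc{Shaffer, J. P.} (1986).
Modified sequentially rejective multiple test procedures.
\textit{J. Amer. Statist. Assoc.} \textbf{81} 826--831.

\bibitem{Westfall}
\textsc{Westfall, P. H., Bretz, F.} and \textsc{Tobias, R. D.} (2013).
Directional error rates of closed testing procedures.
\textit{Stat. Biopharm. Res.} \textbf{5} 345--355.

\bibitem{Wiens}
\textsc{Wiens, B. L.} and \textsc{Dmitrienko, A.} (2005).
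The fallback procedure for evaluating a single family of hypotheses.
\textit{J. Biopharm. Statist.} \textbf{15} 929--942.

\bibitem{Zhao}
\textsc{Zhao, Q., Small, D. S.} and \textsc{Su, W.} (2019).
Multiple testing when many $p$-values are uniformly conservative, with
application to testing qualitative interaction in educational interventions.
\textit{J. Amer. Statist. Assoc.} \textbf{114} 1291--1304.

\end{thebibliography}
\end{document}
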